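\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{The order of determinacy of generic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the codimension of the set of $k$-jets of map-germs which are not sufficient for contact equivalence, for every $k$ and in all dimensions. It follows that the germs of a generic smooth map to a $p$-manifold are determined by their $(p+1)$-jets, both up to contact equivalence and up to topological equivalence, also outside the nice dimensions. We also show that a function with Milnor number $\mu$ and modality $m$ is $(\mu-m+1)$-determined. The bounds are sharp.
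\end{abstract}

\maketitle

\section*{Introduction}

Finite determinacy turns questions about singularities into questions about polynomials. It underlies the classification of stable maps \cite{MatherIV}, the classification of critical points of functions \cite{AGV} and the proof that topologically stable maps are dense \cite{MatherStratify,GWPL}. In each case one has to choose a jet space, large enough to contain all the information about the singularities which occur generically. This paper is about how large it has to be.

For stable germs $(\R^n,0)\to(\R^p,0)$ the answer is due to Mather: they are determined by their $(p+1)$-jets \cite{MatherIV}. This covers generic maps in the nice dimensions, where stable maps are dense \cite{MatherVI}. In the remaining dimensions one relies on the theorem of Tougeron and Mather that the codimension of the set of insufficient $k$-jets tends to infinity with $k$ (see \cite{Tougeron,GWPL}), and works with an unspecified large $k$. The topological counterpart of this theorem goes back to Thom and Varchenko \cite{Thom,Varchenko}, and estimates for it were given by du Plessis \cite{duPlessis}. To our knowledge, neither the exact codimension nor the least admissible $k$ has been found in general.

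The obstacle is the presence of moduli. The classical argument bounds the order of determinacy by the codimension of the orbit. A generic map avoids the families of orbits which have large codimension, but the individual orbits that it meets may have exponentially large codimension (see Example \ref{exCubics}). We show that moduli have no effect on the answer. Our main result, Theorem \ref{thmMain}, says that the $k$-jets which are not sufficient for contact equivalence have codimension exactly
\[
c_k(n,p)=
\begin{cases}
k(p-n+1)&\text{if } n\le p,\\
n-p+k&\text{if } n\ge p.
\end{cases}
\]
This is the codimension of the Morin singularity $A_k$. The least $k$ such that $c_k(n,p)>n$ is
\[
r(n,p)=
\begin{cases}
\left\lfloor \dfrac{n}{p-n+1}\right\rfloor+1&\text{if } n\le p,\\[2ex]
p+1&\text{if } n\ge p,
\end{cases}
\]
and it never exceeds $p+1$. We deduce in Theorem \ref{thmGeneric} that every germ of a generic map is determined by its jet of order $r(n,p)$, up to contact equivalence and also up to homeomorphisms of source and target. In particular, all singularities of topologically stable maps have polynomial models of degree at most $p+1$.

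For functions the same holds with right equivalence. In a generic family with $l$ parameters every germ is $(l+2)$-determined, whatever the values of $l$ and $n$. For a single function, Tougeron's bound $\mu+1$ improves to $\mu-m+1$, where $m$ is the modality (Theorem \ref{thmFunctions}).

The proofs rest on a result of Brian\c{c}on--Skoda type \cite{BS}, shown in Section \ref{secModules}. For a submodule $M$ of finite colength in a free module $F$ over $\cO_{\C^n,0}$, with integral closure $\overline M$, we have
\[
\m^{\ell}F\subseteq M,\qquad \ell=\dim F/\overline M.
\]
The point is that the exponent depends only on $\overline M$. Unlike the codimension of an orbit, the number $\ell$ is controlled by the codimension of a whole family of orbits. We obtain this control in two ways. For $n\le p$ we use a punctual variant of Kleiman's iterated multiple points \cite{Kleiman}, in which $p$ equations are divided by an exceptional divisor at each step, as in the generalised divided differences of \cite{NP} (Section \ref{secBlowups}). For $n\ge p$ we use a form of Teissier's idealistic Bertini theorem \cite{Teissier} (Section \ref{secFamilies}). For $n<p$ the resulting bound is an analogue in jet space of the one conjectured by Beheshti and Eisenbud for fibers of generic projections \cite{BE}, but we do not consider linear projections here.

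The main theorems are proved in Sections \ref{secCodim} and \ref{secGeneric}. Section \ref{secExamples} contains examples about sharpness and about the limits of the statements. Two auxiliary proofs are postponed to Appendix \ref{appProofs}.

\section{Preliminaries}\label{secPrelim}

\subsection*{Terminology}
We write $\cO$ for the ring of germs of holomorphic functions at $0\in\C^n$, or of smooth functions at $0\in\R^n$. Its maximal ideal is $\m$, and $F=\cO^p$. The space of $k$-jets is $J^k(n,p)=\m F/\m^{k+1}F$, with $k\geq 1$. Sections \ref{secModules} to \ref{secFamilies} deal only with the complex case.

A germ $f$ is \emph{$k$-determined} for an equivalence relation if every germ with the same $k$-jet is equivalent to $f$. In this case the jet $j^kf$ is called \emph{sufficient}. Contact equivalence is denoted by $\cK$, and \emph{topological equivalence} means equivalence by germs of homeomorphisms of source and target.

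\subsection*{Determinacy}
Given $f\in\m F$, let $I_f=(f_1,\dots,f_p)\subseteq\cO$ and let $J_f\subseteq F$ be the submodule generated by the partial derivatives of $f$. As usual,
\[
T\cK_e f=J_f+I_fF,\qquad T\cK f=\m J_f+I_fF.
\]
Observe that $\m\cdot T\cK_ef\subseteq T\cK f$. The image of $T\cK f$ in $J^k(n,p)$ is the tangent space to the contact orbit of $j^kf$.

\begin{definition}
We write $W^k=W^k(n,p)$ for the set of jets $j^kf\in J^k(n,p)$ such that
\[
\m^kF\not\subseteq T\cK f+\m^{k+1}F.
\]
\end{definition}

This condition compares the ranks of two matrices, whose entries are polynomials with integer coefficients in the coordinates of $j^kf$. Hence the complex set $W^k$ is constructible, and the real one consists of its real points. Both are $\cK$-invariant, and they contain no jets of submersions. By Nakayama's lemma, $j^kf\notin W^k$ if and only if $\m^kF\subseteq T\cK f$. The following criteria are classical (see \cite{MatherIII,Wall}).

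\begin{prop}\label{propCriterion}
If $j^kf\notin W^k$, then $f$ is $k$-$\cK$-determined. If $p=1$ and $\m^{k-1}\subseteq J_f$, then $f$ is $k$-determined for right equivalence.
\end{prop}

\subsection*{Integral closure}
We identify $g\in F$ with the linear form $\sum g_i\lambda_i$, that is, with a section of $\cO(1)$ on
\[
P=(\C^n,0)\times\PP^{p-1}.
\]
A submodule $M\subseteq F$ generates a subsheaf $\cM(1)$, where $\cM$ is an ideal sheaf on $P$. The \emph{integral closure} $\overline M$ is the module of those $g\in F$ which are sections of $\overline{\cM}(1)$ (see \cite{Gaffney}). For $p=1$ this is the usual integral closure of an ideal.

Let $Y\to P$ be a proper modification, with $Y$ normal, such that $\cM\cO_Y=\cO_Y(-D)$ is invertible. Then $g\in\overline M$ if and only if the pullback of $g$ vanishes on the divisor $D$. The sheaf $\cM$ vanishes at $(x,\lambda)$ exactly when $\lambda$ annihilates all values of $M$ at $x$. Consequently, $M$ has finite colength if and only if $\overline M$ does.

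We use two more standard facts (see \cite{HS}). First, every function $f\in\m$ belongs to $\overline{J_f}$, so that
\begin{equation}\label{eqFunctions}
\overline{T\cK_ef}=\overline{J_f}\qquad\text{for } p=1.
\end{equation}
Second, by Rees' theorem, two $\m$-primary ideals $I\subseteq I'$ with the same multiplicity have the same integral closure.

\subsection*{The canonical stratification}
In the real case, let $\Sigma^s\subseteq J^s(n,p)$ be the set of jets with $\dim F/(T\cK_ef+\m^sF)\ge s$. Its complement carries Mather's \emph{canonical stratification} $\cS^s$, by finitely many $\cK$-invariant semialgebraic submanifolds. Assume that $j^sf(0)\notin\Sigma^s$ and that the jet extension $j^sf$ is transverse to $\cS^s$. Then the canonical Thom stratification of any stable unfolding of $f$ restricts transversally to a Thom stratification of $f$, whose source strata are the preimages of the strata of $\cS^s$. We refer to \cite{MatherStratify} and \cite[Chapter IV]{GWPL} for these results. We only need the following well known consequence.

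\begin{prop}\label{propTrivial}
Let $f_t\colon(\R^n,0)\to(\R^p,0)$, $t\in\R$, be a smooth family of germs. Assume that the jets $j^sf_t(0)$ lie in one stratum of $\cS^s$, and that each $j^sf_t$ is transverse to this stratum at $0$. Then $f_0$ and $f_1$ are topologically equivalent.
\end{prop}
\begin{proof}
See Appendix \ref{appProofs}.
\end{proof}

\section{A bound in terms of the integral closure}\label{secModules}

The first step of the proof below is the Koszul complex argument for Skoda's theorem, as in \cite{Lipman} and \cite[Section 9.6]{Lazarsfeld}. The second step produces sections of an adjoint bundle as Jacobian determinants; a related device appears in \cite{ELSV}.

\begin{thm}\label{thmModules}
Let $M\subseteq F$ be a submodule such that $\ell=\dim F/\overline M$ is finite. Then $\m^\ell F\subseteq M$.
\end{thm}

\begin{proof}
If $n=1$, then in a suitable basis $M$ is a direct sum of principal ideals. Hence $M=\overline M$ and the claim is clear. Assume that $n\ge2$ and $M\ne F$, and let
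\[
N=n+p-1=\dim P.
\]
Since $M$ and $\overline M$ have finite colength, they are generated by polynomial vectors, and we may replace $\cO$ by the local ring $R=\C[x_1,\dots,x_n]_{(x)}$. Let $Y\to P=\PP^{p-1}_R$ be a projective birational morphism, with $Y$ smooth and $\cM\cO_Y=\cO_Y(-D)$. Every element of $\overline M$ gives a section of the line bundle
\[
L=\cO_Y(1)\otimes\cO_Y(-D),
\]
and $L$ is generated by $M$.

The fiber of $Y$ over $x=0$ has dimension less than $N$. Therefore $N$ general linear combinations of a set of generators of $M$ have no common zero on this fiber, and hence they generate $L$. They span a submodule of $M$ with the same integral closure. Thus we may assume that $M$ has $N$ generators.

We identify $\omega_P$ with $\cO(-p)$ in the usual way. For $a\ge p$, this makes $H^0(Y,\omega_Y\otimes L^a)$ a submodule of the symmetric power $S^{a-p}F$.

\medskip
{\bf Step 1:} We show that
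\begin{equation}\label{eqSkoda}
H^0(Y,\omega_Y\otimes L^N)\subseteq M\cdot S^{n-2}F
\end{equation}
inside $S^{n-1}F$. The Koszul complex of the $N$ generators is exact on $Y$. After twisting by $\omega_Y\otimes L^N$ it reads
\[
0\to C_N\to\dots\to C_1\to C_0\to0,\qquad C_j=(\omega_Y\otimes L^{N-j})^{\oplus\binom Nj}.
\]
It suffices to show that $H^0(C_1)\to H^0(C_0)$ is onto, and this holds if $H^{j-1}(Y,C_j)=0$ for $2\le j\le N$.

The bundle $L$ is nef and big over $\operatorname{Spec}R$, because it is globally generated and it is the pullback of $\cO(1)$ on the generic fiber. For $j<N$, the vanishing is then the relative Kawamata--Viehweg theorem \cite[Theorem 1-2-3]{KMM}. For $j=N$, the Grauert--Riemenschneider theorem gives
\[
H^{N-1}(Y,\omega_Y)=H^{N-1}(\PP^{p-1}_R,\omega_P),
\]
which is zero because $N-1>p-1$.

\medskip
{\bf Step 2:} We show that $\m^\ell$ annihilates
\[
S^{n-1}(F/M)=S^{n-1}F\big/M\cdot S^{n-2}F.
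\]
Write $y=x_n$ and $A=\C[y]_{(y)}$. Given sections $h_1,\dots,h_N$ of a line bundle, consider in any local trivialisation the $N$-form
\[
w(h_1,\dots,h_N)=dy\wedge\sum_{i=1}^N(-1)^{i-1}h_i\,dh_1\wedge\dots\wedge\widehat{dh_i}\wedge\dots\wedge dh_N.
\]
Multiplying all $h_i$ by a function $u$ multiplies $w$ by $u^N$. In particular, if $h_1,\dots,h_N\in\overline M$, then $w(h_1,\dots,h_N)$ is a global section of $\omega_Y\otimes L^N$. Moreover, $w$ is alternating, and it is $A$-multilinear because of the factor $dy$.

Let $G\subseteq F$ be the free $A$-module of rank $N$ with basis
\[
\lambda_1,\dots,\lambda_p,\ x_1\lambda_1,\dots,x_{n-1}\lambda_1.
\]
On the chart $\lambda_1=1$, the value of $w$ on this basis is
\[
dy\wedge d\lambda_2\wedge\dots\wedge d\lambda_p\wedge dx_1\wedge\dots\wedge dx_{n-1},
\]
which corresponds to $\pm\lambda_1^{n-1}\in S^{n-1}F$. The submodule $G\cap\overline M$ has colength $d\le\ell$ in $G$. Since $A$ is a discrete valuation ring, $G\cap\overline M$ has a basis $h_1,\dots,h_N$ whose determinant with respect to the basis of $G$ is $y^d$. Then
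\[
w(h_1,\dots,h_N)=\pm y^d\lambda_1^{n-1},
\]
and from (\ref{eqSkoda}) we obtain $y^\ell\lambda_1^{n-1}\in M\cdot S^{n-2}F$.

After linear changes of coordinates, $y$ may be any nonzero linear form in $x_1,\dots,x_n$, and $\lambda_1$ any nonzero linear form in $\lambda_1,\dots,\lambda_p$. The forms of a given degree are spanned by powers of linear forms. Hence $\m^\ell S^{n-1}F\subseteq M\cdot S^{n-2}F$, as claimed.

\medskip
{\bf Step 3:} Let $I$ be the ideal of maximal minors of the $p\times N$ matrix of generators of $M$. It is $\m$-primary, so it has the generic grade $N-p+1=n$, and the Eagon--Northcott complex is a free resolution of $R/I$ (see \cite[Section A2.6]{Eisenbud}). The dual of the last map in this complex is the multiplication $R^N\otimes S^{n-2}F\to S^{n-1}F$. Therefore
\[
S^{n-1}(F/M)\cong\Ext^n_R(R/I,R).
\]
The right hand side is the Matlis dual of $R/I$, and its annihilator is $I$. By Step 2 we have $\m^\ell\subseteq I$, and $IF\subseteq M$ by Cramer's rule.
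\end{proof}

\begin{ex}
For the ideal $M=(x_1^2,\dots,x_n^2)$ we have $\overline M=\m^2$ and $\ell=n+1$, while the colength of $M$ is $2^n$. Since $x_1\cdots x_n\notin M$, the exponent in Theorem \ref{thmModules} cannot be lowered.
\end{ex}

\section{Iterated blowups}\label{secBlowups}

Let $I\subseteq\cO$ be an $\m$-primary ideal. We write $E(I)$ for the fiber over $0$ of the blowup of $I$. It is a projective scheme of dimension $n-1$, and each point $z\in E(I)$ is a hyperplane in $I/\m I$. The preimage of this hyperplane is an ideal
\[
I_z\subset I,\qquad \dim I/I_z=1.
\]
If $\varepsilon$ is a local equation at $z$ of the exceptional divisor, then $I_z$ consists of the $g\in I$ such that $g/\varepsilon$ vanishes at $z$.

\begin{definition}
We let $\cH_0=\{\m\}$ and, for $k\geq 1$,
\[
\cH_k=\{I_z\mid I\in\cH_{k-1},\ z\in E(I)\}.
\]
\end{definition}

The ideals in $\cH_k$ have colength $k+1$ and contain $\m^{k+1}$. We regard $\cH_k$ as a subset of the Grassmannian of subspaces of codimension $k$ in $\m/\m^{k+1}$.

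\begin{rem}
For $I=\m$, the functions $f_i/\varepsilon$ on $E(\m)=\PP^{n-1}$ are the first divided differences of \cite{NP}, restricted to the fiber over a diagonal point. In the following steps we blow up the ideal of all the points chosen so far, and not a diagonal. Chains of integrally closed ideals with steps of length one were studied by Watanabe \cite{Watanabe}. The ideals in $\cH_k$ are not required to be integrally closed.
\end{rem}

\begin{lem}\label{lemDimension}
The set $\cH_k$ is constructible, of dimension at most $k(n-1)$.
\end{lem}

\begin{proof}
We use induction on $k$. Let $T$ be an irreducible locally closed subset of $\cH_{k-1}$. By noetherian induction we are free to shrink $T$. We may thus assume that the ideals $I_t$, $t\in T$, are generated by polynomials $g_1(x,t),\dots,g_a(x,t)$, regular in $t$, whose only common zero is $x=0$. Let
\[
\Gamma\subseteq\C^n\times T\times\PP^{a-1}
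\]
be the closure of the graph of $(g_1:\dots:g_a)$, and let $\Gamma^0=\Gamma\cap\{x=0\}$. Since $\Gamma$ is irreducible, $\dim\Gamma^0\le\dim T+n-1$.

After shrinking $T$, all fibers $\Gamma^0_t$ have dimension at most $n-1$, while every component of $\Gamma_t$ has dimension at least $n$. Hence $\Gamma_t$ is, as a set, the blowup of $I_t$, and $\Gamma^0_t=E(I_t)$. The part of $\cH_k$ which comes from $T$ is the image of $\Gamma^0$ by the morphism $(t,z)\mapsto(I_t)_z$, and the claim follows.
\end{proof}

\begin{lem}\label{lemAlternative}
Let $f\in\m F$. If $I_f$ is not contained in any ideal of $\cH_k$, then $\dim\cO/\overline{I_f}\le k$.
\end{lem}

\begin{proof}
Let $j<k$ be the largest index such that $I_f\subseteq I$, for some $I\in\cH_j$. Then $I_f\not\subseteq I_z$ for all $z\in E(I)$, that is, the functions $f_1/\varepsilon,\dots,f_p/\varepsilon$ have no common zero on $E(I)$. Therefore $I_f$ and $I$ generate the same ideal sheaf on the blowup of $I$, which implies $I\subseteq\overline{I_f}$. The colength of $I$ is $j+1\le k$.
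\end{proof}

\begin{prop}\label{propFinite}
Let $n\le p$. The set of jets $j^kf\in J^k(n,p)$ such that $\m^k\not\subseteq I_f+\m^{k+1}$ has codimension at least $k(p-n+1)$.
\end{prop}

\begin{proof}
If $\m^k\not\subseteq I_f$, then the colength of $\overline{I_f}$ is greater than $k$ (possibly infinite), by Theorem \ref{thmModules}. By Lemma \ref{lemAlternative}, there is some $I\in\cH_k$ containing $f_1,\dots,f_p$. For a fixed $I$, this condition defines a linear subspace of codimension $kp$ in $J^k(n,p)$. By Lemma \ref{lemDimension}, the union of these subspaces has codimension at least $kp-k(n-1)$.
\end{proof}

\section{Tangent spaces to families}\label{secFamilies}

Let $\cP$ be the vector space of polynomial maps $\C^n\to\C^p$ of degree at most $d$, constant terms included. For $g\in\cP$ and $x\in\C^n$, we write $M_x(g)$ for the submodule of $\cO_{\C^n,x}^p$ generated by the partial derivatives of $g$ and by $(g_1,\dots,g_p)\cO_{\C^n,x}^p$. If $g(0)=0$, then $M_0(g)=T\cK_eg$.

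The next statement is a version of the idealistic Bertini theorem (see \cite{Teissier,Gaffney}). Since we need integral dependence on the ambient space, rather than on the zero set of $g$, we include a proof.

\begin{lem}\label{lemBertini}
Let $S\subseteq\cP$ be an irreducible subvariety. For all $g$ in a dense open subset of $S$, and for all $x\in\C^n$, we have $T_gS\subseteq\overline{M_x(g)}$.
\end{lem}

\begin{proof}
We may assume that $S$ is smooth, affine and of positive dimension. On $V=\C^n\times\PP^{p-1}\times S$, consider
\[
\Phi(x,\lambda,g)=\sum_i\lambda_ig_i(x)
\]
and the ideal sheaf $\cN$ generated by the $\partial\Phi/\partial x_j$ and the $g_i(x)$. The restriction of $\cN$ to the fiber over $g$ is the ideal sheaf associated to the modules $M_x(g)$. Let $V'\to V$ be the normalised blowup of $\cN$. Shrinking $S$, we may assume that every component $E$ of the divisor defined by $\cN\cO_{V'}$ dominates $S$.

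Let $\xi$ be a vector field on $S$. At a general point of $E$, both $V'$ and $E$ are smooth and $E\to S$ is a submersion. Hence $\xi$ lifts to a local vector field $\xi'$ on $V'$, tangent to $E$. On a chart, say $\lambda_1=1$, the chain rule gives
\[
\xi'\Phi=\xi\Phi+\sum_{j=1}^n\frac{\partial\Phi}{\partial x_j}\,\xi'x_j+\sum_{i=2}^pg_i\,\xi'\lambda_i.
\]
Let $a$ be the order of $\cN$ along $E$. The two sums vanish along $E$ to order at least $a$. So does $\Phi$, which belongs to $\cN$, and so does $\xi'\Phi$, because $\xi'$ is tangent to $E$. Therefore the same is true of $\xi\Phi$.

Since this holds for every $E$, we conclude that $\xi\Phi$ is integral over $\cN$. Equations of integral dependence restrict to the fiber over any $g\in S$, where $\xi\Phi$ is the linear form associated to the vector $\xi(g)\in T_gS\subseteq\cP$.
\end{proof}

\begin{prop}\label{propFamilies}
Let $n\ge p$ and let $Z\subseteq J^k(n,p)$ be an irreducible locally closed subset containing no jets of submersions. Let
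\[
b=\codim Z+p-n,\qquad d\ge\max(k+1,b).
\]
Then a general polynomial $g\in\m F$ of degree at most $d$ with $j^kg\in Z$ satisfies
\[
\dim F/\overline{T\cK_eg}\le b.
\]
\end{prop}

\begin{proof}
Let $\widetilde Z\subseteq\C^n\times\cP$ be the set of pairs $(x,g)$ such that $g(x)=0$ and the $k$-jet of $g$ at $x$ belongs to $Z$. By translation, $\widetilde Z$ is the product of $\C^n$ and the set of polynomials in the statement. It is irreducible, of dimension $\dim\cP-b$.

Take $(0,g)\in\widetilde Z$ and add to $g$ a homogeneous map $h$ of degree $d$. This does not change the $k$-jet at $0$. The map $(x,h)\mapsto g(x)+h(x)$ is a submersion for $x\neq0$. Hence, for general $h$, the map $g+h$ is a submersion at all of its zeros other than the origin. It follows that $\widetilde Z\to\cP$ is generically injective, and the closure $S$ of its image has codimension $b$.

Let $(x,g)\in\widetilde Z$ be general. Since $S$ is invariant under translations of the source, we may assume $x=0$. Write $M=T\cK_eg$. By Lemma \ref{lemBertini}, the surjection
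\[
\cP\to F/(\overline M+\m^{d+1}F)
\]
vanishes on $T_gS$, so its target has dimension at most $b\le d$. Then two consecutive terms of the chain $\overline M+\m^jF$, with $0\le j\le d+1$, are equal. Nakayama's lemma gives $\m^dF\subseteq\overline M$, and therefore $\dim F/\overline M\le b$.
\end{proof}

\section{The codimension of insufficient jets}\label{secCodim}

\begin{thm}\label{thmMain}
For all $n,p,k\geq 1$, over $\R$ or $\C$, the set $W^k(n,p)$ has codimension $c_k(n,p)$ in $J^k(n,p)$. The set of jets which are not $\cK$-sufficient is contained in $W^k(n,p)$, and it contains an orbit of codimension $c_k(n,p)$.
\end{thm}

\begin{proof}
The real points of a complex algebraic set of dimension $a$ form a set of real dimension at most $a$. Hence it suffices to show the inequality $\codim W^k\ge c_k(n,p)$ in the complex case.

For $n\le p$, the inequality follows from Proposition \ref{propFinite}, because $I_fF\subseteq T\cK f$. For $n\ge p$, assume that $W^k$ contains an irreducible locally closed subset $Z$ of codimension less than $n-p+k$. By Proposition \ref{propFamilies}, there is a germ $g$ with $j^kg\in Z$ and $\dim F/\overline{T\cK_eg}\le k-1$. Theorem \ref{thmModules} gives $\m^{k-1}F\subseteq T\cK_eg$, and therefore $\m^kF\subseteq T\cK g$. This contradicts $j^kg\in W^k$.

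By Proposition \ref{propCriterion}, all insufficient jets lie in $W^k$. It remains to exhibit the orbit. For $n\le p$, take coordinates $(u_1,\dots,u_{n-1},t)$ and the germ
\[
f=(u,0,\dots,0).
\]
The normal space to the orbit of $j^kf$ has a basis consisting of $t,\dots,t^k$, placed in each of the last $p-n+1$ components. For $n>p$, take coordinates $(u_1,\dots,u_{p-1},z_1,\dots,z_{n-p},t)$ and the germ
\[
f=(u,z_1^2+\dots+z_{n-p}^2).
\]
Here a basis is given by $z_1,\dots,z_{n-p},t,\dots,t^k$, placed in the last component. In both cases the orbit has codimension $c_k(n,p)$. The jet $j^kf$ is not sufficient, because $T\cK_ef$ has infinite colength, and the colength becomes finite after adding $t^{k+1}$ to the last component of $f$.
\end{proof}

Now we turn to right equivalence of functions. Let $f$ be a holomorphic function with an isolated critical point, of Milnor number $\mu$ and modality $m$. By Gabrielov's theorem \cite{Gabrielov}, for $k$ large the jets with Milnor number $\mu$ form a subset of $J^k(n,1)$ whose codimension at $j^kf$ is
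\begin{equation}\label{eqModality}
n+\mu-1-m.
\end{equation}
In order to pass from the general member of this set to $f$ itself, we use a form of Teissier's principle of specialisation of integral dependence.

\begin{lem}\label{lemLimit}
Let $g_i\to f$ be a convergent sequence of polynomials of bounded degree. Assume that $f$ and all $g_i$ have a critical point at $0$, with the same finite Milnor number. If $\dim\cO/\overline{J_{g_i}}\le b$ for all $i$, then $\dim\cO/\overline{J_f}\le b$.
\end{lem}
\begin{proof}
See Appendix \ref{appProofs}.
\end{proof}

\begin{thm}\label{thmFunctions}
The following statements hold in any number $n$ of variables.
\begin{enumerate}
\item Over $\R$ or $\C$, the set of jets in $J^k(n,1)$ with $\m^{k-1}\not\subseteq J_f+\m^k$ has codimension $n-1+k$.
\item For a residual set of smooth families of functions with $l$ parameters, every germ of every member is $(l+2)$-determined for right equivalence.
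\item A holomorphic function with an isolated critical point, of Milnor number $\mu$ and modality $m$, satisfies $\m^{\mu-m}\subseteq J_f$. In particular, it is $(\mu-m+1)$-determined for right equivalence.
\end{enumerate}
\end{thm}

\begin{proof}
The set in the first item is constructible, contains $W^k(n,1)$ and contains no jets of submersions. If its complex codimension were less than $n-1+k$, then Proposition \ref{propFamilies} and (\ref{eqFunctions}) would give a germ $g$ with $k$-jet in this set and $\dim\cO/\overline{J_g}\le k-1$. This contradicts Theorem \ref{thmModules}, applied to $J_g$. The real case follows as in Theorem \ref{thmMain}.

For $k=l+2$ this codimension is greater than $n+l$. The second item then follows from Thom's transversality theorem and Proposition \ref{propCriterion}.

For the third item, take $k$ large and replace $f$ by its Taylor polynomial of degree $k$. Let $Z$ be an irreducible component through $j^kf$ of the set of jets with Milnor number $\mu$, having the codimension (\ref{eqModality}). By Proposition \ref{propFamilies} and (\ref{eqFunctions}), $f$ is a limit of polynomials $g_i$ of bounded degree, with Milnor number $\mu$ and $\dim\cO/\overline{J_{g_i}}\le\mu-m$. By Lemma \ref{lemLimit} the same inequality holds for $f$, and Theorem \ref{thmModules} applies.
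\end{proof}

\section{Determinacy of generic maps}\label{secGeneric}

In this section all maps are real and smooth, and spaces of maps have the Whitney topology.

\begin{thm}\label{thmGeneric}
Let $X$ and $Y$ be manifolds of dimensions $n$ and $p$, and let $r=r(n,p)$. For all $f$ in a residual subset of $C^\infty(X,Y)$, the germ of $f$ at every point of $X$ is $r$-determined, both for contact equivalence and for topological equivalence.
\end{thm}

\begin{proof}
Let $U\subseteq J^r(n,p)$ be the complement of the Zariski closure of $W^r$. It is $\cK$-invariant and, by Theorem \ref{thmMain}, its complement has codimension greater than $n$.

First we show that the canonical stratification descends to $U$. Take $s>\dim F/\m^rF$ and let $\pi\colon J^s(n,p)\to J^r(n,p)$ be the projection. Every germ $f$ with $r$-jet in $U$ satisfies
\begin{equation}\label{eqTangent}
\m^rF\subseteq T\cK f.
\end{equation}
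Therefore $\pi^{-1}(U)$ is disjoint from $\Sigma^s$ and, by Proposition \ref{propCriterion}, each fiber of $\pi$ over $U$ lies in a single contact orbit. Since the strata of $\cS^s$ are $\cK$-invariant, over $U$ they have the form $\pi^{-1}(S)$, for finitely many $\cK$-invariant submanifolds $S\subseteq U$. A jet extension $j^sf$ is transverse to $\pi^{-1}(S)$ if and only if $j^rf$ is transverse to $S$.

By Thom's transversality theorem, for $f$ in a residual set the extension $j^rf$ takes values in $U$ and is transverse to all the submanifolds $S$. Fix such an $f$ and a point of $X$, and take coordinates centered at this point and at its image. The germ of $f$ is $r$-$\cK$-determined by Proposition \ref{propCriterion}.

Now let $h\in\m^{r+1}F$ and $f_t=f+th$. All the $f_t$ have the same $r$-jet at $0$, which lies in some $S$. The derivative at $0$ of the extension $j^rf_t$, in the direction $\partial/\partial x_i$, differs from that of $j^rf$ by the class of
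\[
t\,\frac{\partial h}{\partial x_i}\in\m^rF.
\]
By (\ref{eqTangent}), this class is tangent to the contact orbit of $j^rf(0)$, and hence to $S$. Consequently, every $j^rf_t$ is transverse to $S$ at $0$. Proposition \ref{propTrivial} shows that $f$ and $f+h$ are topologically equivalent.
\end{proof}

\begin{cor}\label{corModels}
Every germ of a topologically stable map $X\to Y$ is topologically equivalent to a polynomial germ of degree at most $r(n,p)\le p+1$.
\end{cor}

\begin{proof}
A topologically stable map is topologically equivalent to all nearby maps. Among them there is one satisfying the conclusion of Theorem \ref{thmGeneric}, and each of its germs is equivalent to its Taylor polynomial of degree $r(n,p)$.
\end{proof}

\begin{cor}
For a residual set of families of maps $X\to Y$ with $l$ parameters, every germ of every member is $\cK$-determined by its jet of order $r(n+l,p+l)\le p+l+1$.
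\end{cor}

\begin{proof}
For $k=r(n+l,p+l)$ we have $c_k(n,p)>n+l$, so a generic family avoids $W^k$.
\end{proof}

\section{Examples}\label{secExamples}

\subsection*{Sharpness}
The order in Theorem \ref{thmGeneric} cannot be lowered, for any pair $(n,p)$. To see this, it suffices to find a stable germ which is not $(r-1)$-determined, because a stable germ persists in all nearby maps.

\begin{ex}
Let $n\le p$. Since $(r-1)(p-n+1)\le n$, there is a stable Morin germ of type $A_{r-1}$. It has the form
\[
(u,t)\mapsto(u,g(u,t)),\qquad g(0,t)=(t^r,0,\dots,0),
\]
with $u\in\R^{n-1}$. Subtracting the term $t^r$ does not change the $(r-1)$-jet, and gives a germ which is constant on the $t$-axis. Hence the two germs are neither contact equivalent nor topologically equivalent.

Let $n>p$, and consider the stable germ
\[
(u,z,t)\mapsto\Big(u,\ t^{p+1}+\sum_{i=1}^{p-1}u_it^i+z_1^2+\dots+z_{n-p}^2\Big).
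\]
Replacing $t^{p+1}$ by $t^{p+2}$ does not change the $p$-jet. The fiber over $0$ is a single point for exactly one of the two germs, so again they are not equivalent in either sense.

For functions, the singularity $A_{l+1}$ occurs stably in families with $l$ parameters and is not $(l+1)$-determined. It has $\mu=l+1$ and $m=0$, so the bounds in the last two items of Theorem \ref{thmFunctions} are attained.
\end{ex}

\subsection*{Moduli}
The bounds above cannot be obtained from the codimension of individual orbits.

\begin{ex}\label{exCubics}
In families of functions of $n$ variables with $l=n(n+1)/2$ parameters, critical points with zero Hessian and nonsingular cubic part occur persistently. Their Milnor number is $2^n$, and Tougeron's theorem gives determinacy of order $2^n+1$. Theorem \ref{thmFunctions} gives the order $l+2$ for all germs in a generic family. For these particular germs $\overline{J_f}=\m^2$, and Theorem \ref{thmModules} lowers it to $n+2$.
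\end{ex}

\subsection*{Lack of semicontinuity}
The set $W^k$ need not be closed, which is why we removed its closure in the proof of Theorem \ref{thmGeneric}.

\begin{ex}
Let $f_a(x,y)=(x^2+ay,xy,y^2)$. We have $I_{f_0}=\m^2$, so $j^2f_0\notin W^2$. For $a\ne0$ we have $I_{f_a}=(x^2+ay,x^3)$. Thus $f_a$ has type $A_2$ and $j^2f_a\in W^2$.
\end{ex}

\begin{rem}
Theorem \ref{thmGeneric} is a statement about generic maps. For an arbitrary topologically stable map, Corollary \ref{corModels} gives a polynomial model of degree at most $p+1$ at every point, but we do not claim that the Taylor polynomial of the map is such a model.
\end{rem}

\appendix
\section{Postponed proofs}\label{appProofs}

\begin{proof}[Proof of Proposition \ref{propTrivial}]
It suffices to show that the topological type of $f_t$ is constant for $t$ near any given $t_0$. This is clear if $f_{t_0}$ is a submersion, so assume that it is not. Take a stable unfolding of the germ of
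\[
\widehat f(x,t)=(f_t(x),t)
\]
at $(0,t_0)$. It is also a stable unfolding of the germs of $f_t$ at nearby points. By the results recalled in Section \ref{secPrelim}, its canonical stratification restricts transversally to $f_{t_0}$. Hence it induces a Thom stratification of $\widehat f$, such that $t$ is a submersion on all strata near $(0,t_0)$.

By hypothesis, the axis $\{0\}\times\R$ lies in one source stratum. This stratum consists of critical points, so $\widehat f$ maps it locally diffeomorphically onto a target stratum. Choose on it a lift of $\partial/\partial t$ which is tangent to the axis. As in the proof of Thom's second isotopy lemma \cite[Chapter II]{GWPL}, this lift extends to a pair of $\widehat f$-related controlled vector fields on source and target. Their local flows trivialise $\widehat f$ over the $t$-line and preserve the axes.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemLimit}]
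Let $\mu$ be the common Milnor number. The ideals $K_i=\overline{J_{g_i}}$ contain $\m^b$ and have multiplicity $e(K_i)=\mu$. Passing to a subsequence, we may assume that they have the same colength and that they converge in the corresponding Grassmannian of subspaces of $\cO/\m^b$. The limit is an $\m$-primary ideal $K$, of colength at most $b$, which contains $J_f$.

Choose $a=(a_1,\dots,a_n)$ in $K$ with $\dim\cO/(a)=e(K)$. By changing only the terms of degree less than $b$, we obtain tuples $a^{(i)}$ in $K_i$ converging to $a$. The local intersection multiplicity is upper semicontinuous, so for large $i$
\[
e(K)=\dim\cO/(a)\ge\dim\cO/(a^{(i)})\ge e(K_i)=\mu=e(J_f).
\]
Since $J_f\subseteq K$, the two multiplicities are equal. Rees' theorem gives $K\subseteq\overline{J_f}$, and the claim follows.
\end{proof}

\end{document}
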